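\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\gap}{\mathfrak{e}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Backwards uniqueness through singularities]{Backwards uniqueness for mean curvature flow through neck and conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mean curvature flow of embedded spheres and of connected mean convex surfaces in $\R^3$ is backwards unique through all of its singularities: two such flows which overlap in a set of positive area at one positive time started from the same surface. The same holds for all flows of closed connected surfaces whose singularities are cylindrical, asymptotically conical or compact. Hence the backwards uniqueness conjecture of Daniels-Holgate and Hershkovits follows from Ilmanen's no cylinder conjecture. Nothing is assumed about the neck singularities, which may be degenerate, non-isolated or of Type II.
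\end{abstract}

\maketitle

\section{Introduction}

A closed embedded surface in $\R^3$ has a unique smooth evolution by mean curvature,
\[
(\partial_s x)^\perp=\vec H,
\]
up to its first singular time. While it is smooth, this evolution can also be read backwards: two smooth compact flows that agree at some time agreed at all earlier times \cite{Hu}. Weak solutions continue the flow past singularities, and there it is far less clear that no information is lost. A dumbbell pinches into two pieces, and the smaller piece soon disappears. Does the piece that is left determine the one that is gone?

Daniels-Holgate and Hershkovits conjectured that it does. Their conjecture concerns the outermost flow of \cite{HW}.

\begin{conjecture}[Backwards uniqueness conjecture \cite{DH}]\label{conj}
Let $M^1(s)$ and $M^2(s)$ be the outermost flows of two smooth, closed, connected surfaces in $\R^3$. If $M^1(s_0)=M^2(s_0)$ at a time $s_0$ before extinction, then $M^1(s)=M^2(s)$ for all $s\in[0,s_0]$.
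\end{conjecture}

By \cite{BK,W16}, every tangent flow at a singular point of an outermost flow is a smooth self-shrinker of multiplicity one, and this shrinker is
\begin{enumerate}[(i)]
\item the round cylinder (a \emph{neck singularity}), or
\item asymptotically conical, or
\item compact, or
\item a shrinker other than the cylinder which has a cylindrical end.
\end{enumerate}
Ilmanen's no cylinder conjecture \cite{Il} says that (iv) does not occur. The main theorem of \cite{DH} proves backwards uniqueness at a first singular time at which all singularities are of kind (ii). We treat (i), (ii) and (iii) together, at all times.

\begin{definition}[Tame flow]
A \emph{tame flow} is a unit-regular, cyclic, integral Brakke flow in $\R^3$ which starts from a smooth closed embedded surface, and which has at each singular point a multiplicity one tangent flow of kind (i), (ii) or (iii). We write $M(s)$ for the time slices of its support.
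\end{definition}

\begin{theorem}[Backwards uniqueness through singularities]\label{main}
Let $M^1(s)$ and $M^2(s)$ be tame flows with connected initial surfaces. If $M^1(s_0)\cap M^2(s_0)$ has positive area for some $s_0>0$, then $M^1(0)=M^2(0)$.
\end{theorem}

\begin{corollary}\label{cor}
Conjecture \ref{conj} holds if each of the two initial surfaces is an embedded sphere, or is mean convex, or is generic. More generally, it holds if neither flow has a singularity of kind (iv). In particular, the no cylinder conjecture implies Conjecture \ref{conj}.
\end{corollary}

\begin{remark}[What is left open]
We do not treat singularities of kind (iv), so we do not prove Conjecture \ref{conj} unconditionally in higher genus. If such a singularity exists, we cannot exclude that neck singularities accumulate at it along a cylindrical end.
\end{remark}

\subsection{Comparison to previous works}

The closest result is that of \cite{DH}, which holds in all dimensions and builds on \cite{ESS,LP,W14}. We take from it the division of the problem into a rate of convergence and a conditional uniqueness theorem. Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} proved backwards uniqueness for the conjugate \emph{linearized} equation at \emph{nondegenerate} cylindrical singularities, and used it to show that generic flows have finitely many singularities. Arbitrary neck singularities pose three further difficulties.

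\begin{enumerate}[(A)]
\item A Carleman estimate needs a description of a full backward neighbourhood of the singular point. For nondegenerate necks this is available \cite{SX}. For degenerate necks, \cite{SWX} gives the leading asymptotics in a shrinking region, but this does not exclude earlier singularities accumulating at the point. Related unique continuation and finiteness results hold under additional hypotheses \cite{HZ,Ze}.
\item Degenerate necks can be of Type II \cite{AV}, also at later singular times \cite{Ch}. The metric then changes too quickly for the weights of \cite{DH}, which rely on a Type I bound.
\item After a neck pinches, one side may disappear. The two flows are then known to agree only on the other side, and one is not known to be a graph over the other.
\end{enumerate}

Several of our tools are borrowed. We use Angenent's parameter trick \cite{An} to continue the flow to complex domains, whose shape is suggested by the control theory of the heat equation \cite{MRR}. The profiles we find for degenerate necks are those of the rotationally symmetric examples in \cite{AV}. Our Carleman identity is a variant of the usual one \cite{ESS,W14}, and one of our weights uses Lieberman's regularized distance \cite{Li}.

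\subsection{Proof outline}

Fix a time $s_1>0$ and let $t=s_1-s$ be the backward time. A subscript, as in $M_t$, always refers to $t$. Difficulty (A) is resolved by the following theorem.

\begin{theorem}[The past of a neck singularity]\label{neck}
Let $(x,t)=(0,0)$ be a neck singularity of a tame flow. In a suitable neighbourhood of $0$, the flow is smooth and connected for small $t>0$, and one of the following holds there.
\begin{enumerate}[(a)]
\item (Collapse) $M_0$ is a Lipschitz curve of singular points.
\item (Two horns) $M_0\setminus\{0\}$ consists of two regular annuli, and $|A|\le Ct^{-1/2}$.
\item (Horn and cap) $M_0\setminus\{0\}$ is one regular annulus, and $\max|A|$ is comparable to $t^{-1+1/m}$ for an odd integer $m\ge3$.
\item (Two caps) $M_t$ is a sphere which shrinks to $0$.
\end{enumerate}
\end{theorem}

To prove it, we attach to each cross-section of the neck the time $T(z)$ by which it is expected to outlive the singularity, and extend $T$ to complex heights $z$. The three circles theorem shows that either $T$ vanishes to finite order or the whole tube collapses at once.

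Together with the known structure of singularities of kinds (ii) and (iii), Theorem \ref{neck} shows that a tame flow is smooth for $0<t\le t_0$, for some $t_0>0$, and that its singular set at $t=0$ has zero area. By a \emph{component} we mean a connected component $(M_t)_{0<t\le t_0}$ of this smooth flow, together with its Hausdorff limit $M_0$. It is \emph{surviving} if $M_0$ contains a regular point.

\begin{theorem}[Rate of convergence]\label{rate}
Let $M_t$ and $N_t$ be components of two tame flows. Suppose that $M_0$ and $N_0$ coincide near one point which is regular for both. Then
\begin{equation}\label{fast}
\sup_{x\in M_t}\dist(x,N_t)=O\big(\exp(-t^{-\beta})\big)\qquad\text{for every }\beta<1 .
\end{equation}
\end{theorem}

\begin{theorem}[Conditional uniqueness]\label{cond}
Let $M_t$ and $N_t$ be surviving components of two tame flows. If \eqref{fast} holds, then $M_t=N_t$ for all small $t$.
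\end{theorem}

Both theorems come from one Carleman inequality with different weights. For (B) we use a convex weight on the cap whose gradient is much larger than the speed of the cap. For (C) we propagate smallness and graphicality together: first into the singularity along one end, then across it, and then out along the other ends.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal Z(s)$ be the set of points which are regular for both flows at time $s$ and near which the two slices coincide. Let $a(s)$ be its area. For $s>0$ the regular parts are real analytic and the singular sets have zero area. Hence $a_*:=a(s_0)>0$. Put
\[
s_1=\inf\{s\in(0,s_0]: a(s)\ge a_*\},
\]
and take $s^j\to s_1$ with $s^j\ge s_1$, $s^j>0$ and $a(s^j)\ge a_*$.

Suppose $s_1>0$. Cover the two singular sets at time $s_1$ by finitely many balls whose squared radii sum to less than $\eps$. By the monotonicity formula, $M^1(s^j)$ has area at most $C\eps$ in these balls. Outside them the slices converge smoothly, and by analyticity every limit of points of $\mathcal Z(s^j)$ there lies in $\mathcal Z(s_1)$. So $a(s_1)\ge a_*$. By Theorems \ref{rate} and \ref{cond}, each component of the first flow whose limit meets $\mathcal Z(s_1)$ is also a component of the second flow shortly before $s_1$. Since area decreases along the flow, $a(s)\ge a_*$ for $s$ slightly less than $s_1$. This is a contradiction.

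Thus $s_1=0$. For large $j$ the slices at time $s^j$ are connected analytic surfaces with a common open subset, so they are equal. Now let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Outermost flows are supports of unit-regular, cyclic, integral Brakke flows \cite{HW,BK}, so they are tame if (iv) does not occur. Only spheres and cylinders occur for embedded spheres \cite{BK,Br}, for mean convex surfaces \cite{Wh03} and for generic surfaces \cite{BK,CCMS}. A slice before extinction has positive area. By Theorem \ref{main} the initial surfaces agree, and hence so do their outermost flows.
\end{proof}

\subsection{Organization}
Section \ref{sec:prelim} states the known results that we use. Theorem \ref{neck} is proved in Section \ref{sec:neck}, Theorem \ref{cond} in Section \ref{sec:cond}, and Theorem \ref{rate} in Section \ref{sec:rate}.

\section{Preliminaries}\label{sec:prelim}

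We write $\vec H=-H\nu$. The induced metric is $g$, its connection is $\nabla$, and $\bar\nabla$ is the Euclidean derivative. The derivative $\partial_s=-\partial_t$ of a function on the flow is taken along the normal motion, and $P=\partial_s-\Delta$. The symbols $\lesssim$ and $\asymp$ denote inequalities up to constants. In local statements at a singular point, $o(1)$ refers to the limit $(x,t)\to(0,0)$. The \emph{regularity scale} at a point is the largest radius of a parabolic ball about it in which the flow is a single smooth graph with scale invariant bounds.

\subsection{Neck singularities}

Let $(0,0)$ be a neck singularity. The tangent flow is unique \cite{CM}, and we take its axis to be the $z$-axis, with direction $e_3$. Every limit of rescalings about points tending to $(0,0)$, at scales tending to zero, has entropy at most that of the cylinder. So the following applies to it.

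\begin{theorem}[{\cite[Theorem 1.2]{CHH}}]\label{chh}
An ancient, unit-regular, cyclic, integral Brakke flow in $\R^3$ with entropy at most that of the cylinder is a plane, a round shrinking sphere, a round shrinking cylinder, a bowl soliton or an ancient oval.
\end{theorem}

By local regularity \cite{Wh05}, it follows that at the regular points near $(0,0)$ we may take $H>0$, and the regularity scale is comparable to $1/H$. If regular points $X_k$ tend to $(0,0)$, then the rescalings by $H(X_k)$ about $X_k$ subconverge smoothly to one of the four non-flat flows above. We call the limit a \emph{model}. All models except the cylinder are strictly convex. On each model $H$ is bounded in the past. On each model except the bowl, $\sup H$ tends to zero in the distant past (see \cite{ADS} for the oval).

\begin{theorem}[{\cite{SX}, \cite[Theorem 1.4]{SWX}}]\label{dich}
Let $\tau=-\log t$ and $y=z/\sqrt t$. The graph function of $M_t/\sqrt t$ over the cylinder either equals $\frac{\sqrt2}{4\tau}(y^2-2)+o(1/\tau)$ (the nondegenerate case), or is $O(e^{-c\tau})$ for some $c>0$ (the degenerate case).
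\end{theorem}

The cited estimates are in the Gaussian $L^2$ norm. By interior estimates and interpolation they hold in $C^\infty_{\rm loc}$.

\subsection{Compact and conical singularities}

At a singularity of kind (iii), a smooth component shrinks to the point \cite{Sch}. At a singularity $(0,0)$ of kind (ii), $M_t/\sqrt t$ converges in $C^\infty_{\rm loc}$ to the shrinker, which is connected, and the regularity scale is $\gtrsim\sqrt t$. Moreover, for each $\eps>0$ there are $R,\rho>0$ such that, for small $t\ge0$, the set $M_t\cap\{R\sqrt t<|x|<\rho\}$ is a finite union of regular annuli, the \emph{ends}, on which
\begin{equation}\label{cone}
|\nabla^kA|\le C_k|x|^{-k-1},\qquad |\langle x,\nu\rangle|\le\eps|x| .
\end{equation}
The constants $C_k$ do not depend on $\eps$. See \cite{CS} and \cite[Section 2.1]{DH}. All this is also true at a regular point, with a plane as the shrinker, and we allow this case when we speak of a \emph{conical point}.

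\subsection{Regular points}

The slices of a smooth flow are real analytic, with scale invariant bounds at the regularity scale \cite{Fr}. We also need the following local result.

\begin{theorem}[{\cite{EF}; see \cite[Section 4.1]{DH}}]\label{reg}
Suppose that two flows are smooth near a point up to $t=0$, and coincide near that point at $t=0$. Then on a smaller neighbourhood their distance at time $t$ is $O(e^{-c/t})$ for some $c>0$.
\end{theorem}

\section{The past of a neck singularity}\label{sec:neck}

Let $(0,0)$ be a neck singularity. For a smooth function $h$ on $\R^3$, define at nearby regular points
\[
J=\langle\bar\nabla h,\nu\rangle,\qquad w=-J/H,\qquad q=\partial_sh=wH^2 .
\]
We first describe the central part of the neck.

\begin{proposition}[The central tube]\label{central}
Unless alternative (a) of Theorem \ref{neck} holds, there are an integer $m\ge2$, constants $\eps_*,b>0$, and a smooth function $h$ with $h(0)=0$ and $\bar\nabla h(0)=e_3$, with the following properties. Put $\ell=t^{1/m}$. Near the origin, $M_t\cap\{|h|\le\eps_*\ell\}$ is an annulus, all of whose models are cylinders with axis $e_3$. On it
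\[
H^{-2}=(2+o(1))(t+T_*(h))\asymp t,\qquad
w=T_*'(h)+\begin{cases}o(\sqrt t/|\log t|),&m=2,\\ O(t^{1+b}/\ell),&m\ge3.\end{cases}
\]
For $m\ge3$, $T_*(h)=c_*h^m$ with $c_*\ne0$. For $m=2$, $T_*$ is given by $T_*(0)=0$ and $T_*'(h)=h/|\log h^2|$, and $\eps_*$ may be arbitrarily large.
\end{proposition}

In the nondegenerate case this is Theorem \ref{dich}, with $m=2$ and $h=z$. In the next two subsections we assume that the singularity is degenerate.

\subsection{Holomorphic tubes}

A piece of $M_t$ is a \emph{tube} over an interval of heights if its horizontal sections are strictly convex closed curves. Let $S(z,\theta,t)$ be their support function, and let $\e=(\cos\theta,\sin\theta)$. In the parametrization $(S\e+S_\theta\e_\theta,z)$ we have $\nu=(\e,-S_z)/\sqrt{1+S_z^2}$, and the flow equation is
\begin{equation}\label{supp}
-\frac{\partial S}{\partial t}=\frac1{1+S_z^2}\Big(S_{zz}-\frac{S_{z\theta}^2}{S+S_{\theta\theta}}\Big)-\frac1{S+S_{\theta\theta}} .
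\end{equation}
Let $\Pi$ be the projection onto the span of $\cos\theta$ and $\sin\theta$. Write
\[
S=\xi(z,t)\cdot\e+\sqrt{2t}\,(1+v),\qquad \Pi v=0,\qquad p=\xi_z,\qquad U=(p,v),
\]
and use $\tau=-\log t$ as the time variable. Let $\cN$ be $\sqrt t$ times the right side of \eqref{supp}. It is an analytic expression in $U$ and its derivatives with respect to $\theta$ and $\partial:=\sqrt t\,\partial_z$. The equation becomes
\begin{equation}\label{proj}
p_\tau\cdot\e=\partial\,\Pi\cN,\qquad v_\tau=\tfrac12(1+v)+\tfrac1{\sqrt2}(1-\Pi)\cN .
\end{equation}
We collect the terms that involve $\partial$ in a remainder $\cR$:
\begin{gather}
U_\tau=(0,\Phi(U))+\cR(U),\label{sys}\\
\Phi(U)=\frac{1+v}2-\frac{1-\Pi}2\,\frac{1+p\cdot p}{(1+(p\cdot\e)^2)(1+v+v_{\theta\theta})}.\nonumber
\end{gather}
The linearization of $\Phi$ at $0$ is $v+\frac12v_{\theta\theta}$. It has the eigenvalue $1$ on constants, and eigenvalues $\le-1$ on the other modes of $v$.

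We allow complex $z$ and complex valued $U$. For fixed $z$, the norm of $U$ at one time is $|p|+\|v\|_{C^{2,1/2}(S^1)}$. On $S^1\times[\tau,\tau+1]$, the norm $\|\cdot\|_\tau$ is the parabolic H\"older norm of order $2+\frac12$ for $v$, and of order $\frac12$ for $p$ and for forcing terms. Fix a small absolute constant $\eps$. If $U,U'$ are holomorphic with norm at most $2\eps$ on a disc $B(z,\delta)$ with $\delta\ge\sqrt t$, then Cauchy's estimates give, at the point $z$,
\begin{equation}\label{cauchy}
\|\cR(U)\|_\tau\le C\frac{\sqrt t}\delta,\qquad
\|\cR(U)-\cR(U')\|_\tau\le C\frac{\sqrt t}\delta\sup_{B(z,\delta)}\|U-U'\|_\tau .
\end{equation}

We measure the unstable mode by the area of the section. Define
\begin{gather*}
T=\frac t{2\pi\sqrt{1+p\cdot p}}\int_0^{2\pi}(1+v)(1+v+v_{\theta\theta})\,d\theta-t,\\
1+v_*=\sqrt{(1+T/t)(1+(p\cdot\e)^2)} .
\end{gather*}
Since $\int(1+(p\cdot\e)^2)^{-1}d\theta=2\pi/\sqrt{1+p\cdot p}$, the quantity $T$ is conserved when $\cR=0$. In general,
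\begin{equation}\label{drift}
\|p_\tau\|_\tau+\|T_\tau/t\|_\tau\le C\|\cR\|_\tau .
\end{equation}
The pair $(p,v_*)$ has the same $T$ as $(p,v)$. If $p$ and $T$ are constant, it describes a tilted shrinking cylinder and solves \eqref{sys} with $\cR=0$.

For a small absolute constant $a_0$, define the lens
\[
D_\rho=\bigcup_{x\in(-\rho,\rho)}B\big(x,a_0(\rho^2-x^2)/\rho\big)\subset\mathbb C .
\]
Then $D_\rho=\rho D_1$ and $B(0,a_0\rho)\subset D_\rho\subset B(0,\rho)$. For $\rho'<\rho$, the lens $D_\rho$ contains the $a_0(\rho-\rho')$-neighbourhood of $D_{\rho'}$.

\begin{lemma}[One step]\label{step}
There are $\eps_0>0$ and $C_0$ such that the following holds sufficiently near the singular point. Suppose that at time $\tau$ the flow contains a tube over $(-\rho,\rho)$, with $\rho\ge2C_0\sqrt t$, and that $U$ extends holomorphically to $D_\rho$ with norm at most $\eps_0$. Put $\rho''=\rho-C_0\sqrt t$. Then the tube persists over $(-\rho'',\rho'')$ during $[\tau,\tau+1]$, and $U$ is holomorphic on $D_{\rho''}$ with $\|U\|_\tau\le\eps$.

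Moreover, for each fixed $L$ and large $\tau$, $U(\cdot,\tau)$ is holomorphic on $D_{L\sqrt t}$, and its norm there tends to zero as $\tau\to\infty$.
\end{lemma}

\begin{proof}
Rescale so that $t$ runs from $1$ to $1/e$. Put $\rho'=\rho-C_0/2$ and $Y=S-\xi(z,1)\cdot\e-\sqrt{2t}$. The only model containing a piece of a cylinder is that cylinder. So, if $\eps_0$ is small, the tube persists over $[-\rho',\rho']$, and there $Y$ is as small as we like in $C^4$. By \eqref{supp},
\[
-Y_t=Y_{zz}+(Y+Y_{\theta\theta})/(2t)+\mathcal Q .
\]
Here $\mathcal Q$ is holomorphic in the $2$-jet of $Y$ and in $p(z,1)$, $p_z(z,1)$. Both $\mathcal Q$ and its differential in the $2$-jet of $Y$ vanish when all these arguments do.

Let $\phi(x)=a_0(\rho'^2-x^2)/\rho'$. For complex $\lambda$ with $|\lambda|<1$, substitute
\[
z=x+\lambda\phi(x),\qquad \partial_z=(1+\lambda\phi')^{-1}\partial_x .
\]
Consider the resulting equation for a function $Y^\lambda$ on $[-\rho',\rho']\times S^1$. Prescribe the initial value $Y(x+\lambda\phi(x),\theta,1)$, and the values of $Y$ at $x=\pm\rho'$. These data are small and holomorphic in $\lambda$. They satisfy the compatibility conditions, because $\phi(\pm\rho')=0$ and $Y$ solves the equation at these real points.

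The Schauder constant of the linear part for $\lambda=0$ does not depend on $\rho'$, and the substitution perturbs this linear part by $O(a_0)$. The contraction principle, applied among functions with the prescribed data, therefore gives a unique small solution $Y^\lambda$, holomorphic in $\lambda$. For real $\lambda$, uniqueness gives $Y^\lambda(x)=Y(x+\lambda\phi(x))$. So $\lambda\mapsto Y^\lambda(x)$ extends $Y$ holomorphically to the disc $B(x,\phi(x))$. These extensions agree on overlaps, and Cauchy's estimate bounds $p$ on $D_{\rho''}$.

For the last statement, take $\rho'$ fixed and $Y=S-\sqrt{2t}$. Replace $\phi(x)$ by $\chi(t)\phi(x)$, where $\chi=0$ near the initial time and $\chi=1$ at the final time. Now only real data are needed. This adds a first order term, so the linear estimate depends on $\rho'$. But the data tend to zero as $\tau\to\infty$, so the same argument applies.
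\end{proof}

Choose $b\in(0,1/24)$ with $5b$ less than the rate $c$ in Theorem \ref{dich}. Then choose $\eps_1\ll\eps_0$, $K\gg1/(b\eps_1)$ and $\eps_2\ll\eps_1K^{-4}$. After a parabolic dilation we may assume that at $\tau=0$ the function $U$ is holomorphic on $D_{K^2}$ with norm at most $\eps_2$, and that
\begin{equation}\label{low}
|\partial_z^kT(0,\tau)|\le\eps_2\,t^{1+4b-k/2}\qquad(k\le2,\ \tau\ge0).
\end{equation}
Put $t_j=e^{-j}$ and $\delta_j=Kt_j^{1/2-b}$. Starting from $\rho_0=K^2$, define
\[
\rho_j^*=\sup\{\rho\le\rho_j:\ |T(\cdot,j)|\le\eps_1t_j\text{ on }D_\rho\},\qquad \rho_{j+1}=\rho_j^*-\delta_j .
\]
We will use the following elementary bound. If $f$ is holomorphic on $D_\rho$, and $f_{<k}$ is its Taylor polynomial of degree less than $k$ at $0$, then
\begin{equation}\label{taylor}
|f(z)-f_{<k}(z)|\le C_k(|z|/\rho)^k\sup_{D_\rho}|f|\qquad(z\in D_\rho).
\end{equation}

\begin{lemma}[Continuation]\label{cont}
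For all $j$ we have $\rho_j\ge\rho_j^*\ge K^2t_j^{1/2-2b}$. For $0\le\tau\le j$ the flow contains a tube over $(-\rho_j,\rho_j)$, the function $U$ is holomorphic on $D_{\rho_j}$ with norm at most $\eps_0$, and there
\begin{equation}\label{slow}
|p_\tau|+|T_\tau|/t+\|v-v_*\|\le Ct^b/K .
\end{equation}
\end{lemma}

\begin{proof}
We use induction. Suppose that the second sentence holds for $j$, and that $\rho_i\ge K^2t_i^{1/2-2b}$ for $i\le j$. Apply \eqref{taylor} with $k=3$ to $T(\cdot,0)$ and to each increment $T(\cdot,i+1)-T(\cdot,i)$, and use \eqref{low} for the Taylor polynomial of $T(\cdot,j)$. On the lens of radius $K^2t_j^{1/2-2b}$ this gives
\[
|T(\cdot,j)|\le C\eps_2K^4t_j+\frac CK\sum_{i\le j}t_i\,(t_j/t_i)^{3/2-6b}\le\eps_1t_j .
\]
Hence $\rho_j^*\ge K^2t_j^{1/2-2b}$, and so $\rho_{j+1}\ge K^2t_{j+1}^{1/2-2b}$.

Now apply Lemma \ref{step} on $D_{\rho_j^*}$. By \eqref{cauchy}, $\|\cR\|_j\le Ct_j^b/K$ on $D_{\rho_{j+1}}$, and the same holds for the earlier steps. So \eqref{drift} bounds $p_\tau$ and $T_\tau$. The function $v_*$ solves the equation for $v$ up to an error $O(t^b/K)$. Since $v$ and $v_*$ have the same $T$, the mean of $v-v_*$ is $O(\eps)\|v-v_*\|$. The other modes of $v-v_*$ thus solve a linear equation with spectrum in $(-\infty,-1]$, perturbed by $O(\eps)$ and forced by $O(t^b/K)$. This gives \eqref{slow} up to time $j+1$. Finally $|p|\le\eps_2+C/(bK)$ and $|T|\le C\eps_1t$, so the norm of $U$ is at most $C\eps_1\le\eps_0$.
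\end{proof}

\subsection{Degenerate necks have finite order}

The main point is that the radii $\rho_j$ cannot tend to zero slowly.

\begin{lemma}\label{noslow}
If $\rho_j\to0$, then $\liminf_{j\to\infty}\rho_{2j}/\rho_j=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: an obstruction function.} Fix an integer $n\ge2$ and let $j$ be large. We correct the data at time $j$ so that the solution stays small forever, up to a tiny error in the equation.

For fixed $z$, consider $U'_\tau=(0,\Phi(U'))+f$ on $[j,\infty)$, where $\sup e^{(\tau-j)/2}\|f\|_\tau$ is small. Require that $U'(j)$ agrees with $U(j)$ except in the mean of $v$. Integrate the mean backwards from infinity and all other modes forwards. The contraction principle gives a unique small bounded solution. It is holomorphic in the data, and Lipschitz in $f$ with respect to the weighted norm above.

Let $U^0$ be the solution with $f=0$, and let $U^{i+1}$ be the solution with $f=\cR(U^i)$. Perform $n'$ such steps, reducing the radius of the lens by $\delta_j/n'$ each time. By \eqref{cauchy}, each step multiplies the successive differences by at most $Cn'e^{-bj}$. If $n'=n'(n,b)$ is large, we obtain a small holomorphic $\tilde U$ on $D_{\rho_j-\delta_j}$ which solves \eqref{sys} on $[j,\infty)$ up to an error at most $e^{-(n+3)j}$. Its function $\tilde T$ is $O(t)$. Integrating \eqref{drift} from infinity therefore gives $|\tilde T|\le\eps_1t/2$. Define
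\[
F(z)=v(z,\cdot,j)-\tilde v(z,\cdot,j).
\]
This is independent of $\theta$, holomorphic on $D_{\rho_j-\delta_j}$, and bounded by $1$.

\emph{Step 2: $F$ measures the lifetime.} We claim that
\begin{gather}
|F|\le Ce^{-(n-1)j/2}\quad\text{on }D_{\rho_{nj}-2\delta_j},\label{F1}\\
|F|\le e^{-3j}\text{ on }D_\rho,\ \rho\le\rho_j-\delta_j\quad\Longrightarrow\quad\rho_{2j}\ge\rho-2j\delta_j .\label{F2}
\end{gather}
On $[j,k]$ let $W=U-\tilde U$, let $f$ be the difference of the forcing terms, and put $[W]_a=\sup e^{-a(\tau-j)}\|W\|_\tau$. The linear part of \eqref{sys} has spectrum in $\{1,0\}\cup(-\infty,-1]$, and $W(j)=(0,F)$. Therefore, at each $z$,
\[
[W]_{1/2}\le Ce^{-(k-j)/2}+C[f]_{1/2},\qquad [W]_2\le C|F|+C[f]_2 .
\]
For the first inequality we integrate the mean backwards from $k$ and the other modes forwards. For the second we integrate everything forwards.

Insert \eqref{cauchy} and iterate $n'$ times as before. This replaces the terms containing $f$ by $Ce^{-(n+3)j}$, at the cost of reducing the radius by $\delta_j$. The first inequality, with $k=nj$, now gives \eqref{F1}. Under the hypothesis of \eqref{F2}, the second gives $\|W\|\le Ce^{-j}$ up to time $k\le2j$ on the lens of radius $\min(\rho,\rho_k)-\delta_j$. Hence $\rho_k^*\ge\min(\rho,\rho_k)-\delta_j$, and \eqref{F2} follows by induction on $k$.

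\emph{Step 3: three circles.} Let $\rho''<\rho'<\rho$. Suppose $|F|\le1$ on $D_\rho$ and $|F|\le e^{-L}$ on $D_{\rho''}$. Then, with absolute constants $c$ and $C_1$,
\begin{equation}\label{three}
-\log|F|\ge\frac{cL}{\log(2\rho/\rho'')}\Big(\frac{\rho-\rho'}{\rho-\rho''}\Big)^{C_1}\quad\text{on }D_{\rho'} .
\end{equation}
Indeed, Hadamard's three circles theorem about $0$ reduces this to the case $\rho''\ge a_0\rho/4$. Then, for $\zeta\in D_1$, apply it along a chain of the discs $B(\sigma\zeta,a_0(\rho-\sigma))\subset D_\rho$, with $\sigma$ running from $\rho''-c(\rho-\rho'')$ to $\rho'$. This takes at most $C+C\log\frac{\rho-\rho''}{\rho-\rho'}$ steps.

Suppose that the lemma is false, so that $\rho_{2j}\ge c_1\rho_j$ for all $j$. Then $\rho_j\gtrsim j^{-C}$, which is much larger than $j\delta_j$. Take $n=2^k$, with $k$ large and fixed. We claim that, for large $j$,
\begin{equation}\label{incr}
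\rho_j-\rho_{2j}\le\frac1{2k}(\rho_j-\rho_{2^kj})+8j\delta_j .
\end{equation}
If not, apply \eqref{three} and \eqref{F1} with the three radii $\rho_{nj}-2\delta_j$, $\rho'=(\rho_j+\rho_{2j})/2$ and $\rho_j-\delta_j$. We get $-\log|F|\ge c\,2^kk^{-C_1-1}j\ge3j$ on $D_{\rho'}$. By \eqref{F2}, $\rho_j-\rho_{2j}\le4j\delta_j$. So \eqref{incr} holds after all.

Sum \eqref{incr} over $j=j_0,2j_0,4j_0,\dots$ Since $\rho_j\to0$, we obtain $\rho_{j_0}\le\frac12\rho_{j_0}+Cj_0\delta_{j_0}$. This is false for large $j_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{central}]
\emph{There are no other sheets.} For $\tau\in[j-1,j]$, the tube is all of the flow near the origin at heights $|z|\le\rho_j/2$. Otherwise, take points off the tube which tend to the origin, and blow up at the scale of their horizontal distance to the tube. This distance is $o(\rho_j)$, because the tangent flow is a cylinder. One slice of the limit then contains a complete surface, or a complete curve of singular points, and also a point off it. No flow in Theorem \ref{chh} does so.

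If $\inf\rho_j>0$, then the tube shrinks to a Lipschitz curve and (a) holds. From now on assume $\rho_j\to0$.

\emph{The radii decay like a power of $t$.} Put $x_k=-\log\rho_k$. Fix a large $j$ and let $f=T(\cdot,j)$. For integers $k\in[j,(1+b/2)j]$, Lemma \ref{cont} gives
\[
|T(\cdot,k)-f|\le Ct_j^{1+b}=o(t_k)\ \text{ on }D_{\rho_k},\qquad \delta_j=o(\rho_k).
\]
For real $k$ in this interval, let $e^{-y(k)}\le a_0\rho_j$ be the largest radius of a disc about $0$ on which $|f|\le e^{-k}$. By the three circles theorem, $y$ is convex and nondecreasing. The definition of the radii gives
\[
a_0\rho_k\le e^{-y(k)},\qquad \rho_k\ge e^{-y(k+C)}-C\delta_j\ge\tfrac12e^{-y(k+C)} .
\]
Since $|y|\lesssim j$, convexity bounds the slope of $y$ on $[j,(1+b/3)j]$. Hence $|x_k-y(k)|\le C$ on $[j,(1+b/4)j]$.

Take integers $k_i$ with $k_{i+1}/k_i\to1+b/10$, and let $\mu_i$ be the difference quotient of $x_k$ between $k_i$ and $k_{i+1}$. The approximate convexity just proved gives $\mu_{i+1}\ge\mu_i-C/k_i$. So $\mu_i$ has a limit $\mu\ge0$, and $\mu_i\le\mu+C/k_i$. If $\mu=0$, then $x_{2j}-x_j$ is bounded, contrary to Lemma \ref{noslow}. Thus
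\[
\rho_j=t_j^{\mu+o(1)},\qquad 0<\mu\le\tfrac12-2b .
\]

\emph{The profile.} Suppose that holomorphic functions $f_j$ on $D_{\rho_j}$ satisfy $|f_{j+1}-f_j|\le t_j^{a-o(1)}$ on $D_{\rho_{j+1}}$, where $a>0$. Then there is a polynomial $f_\infty$ with $|f_j-f_\infty|\le t_j^{a-o(1)}$ on $D_{\rho_j}$. Indeed, the Taylor coefficients of degree $k<a/\mu$ converge at the rate $t_j^{a-k\mu-o(1)}$, and the rest is bounded by summing \eqref{taylor} over the increments. The same is true for the lenses $D_{\rho_j/2}$.

By \eqref{slow}, it follows that $|T-T_\infty|\le t^{1+b-o(1)}$ on $D_{\rho_j}$ for a real polynomial $T_\infty$. Since $|T|\lesssim t$ there, $T_\infty$ has no term of degree less than $1/\mu$. If it had no term of degree $1/\mu$ either, then $T=o(t)$ on $D_{\rho_j}$. Then $\rho_j^*=\rho_j$ for all large $j$, and $\rho_j=\sum_{i\ge j}\delta_i\lesssim\delta_j$, contrary to Lemma \ref{cont}. So $m=1/\mu\ge3$ is an integer, and $T_\infty=c_*z^m+O(z^{m+1})$ with $c_*\ne0$. Now $\rho_j^*\ge\min(\rho_j,ct_j^{1/m})$ for large $j$, and $\rho_j^*<\rho_j$ infinitely often. By induction, $\rho_j\ge ct_j^{1/m}$ for large $j$.

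\emph{The axis.} If $v=v_*$ and the $\partial$-derivatives are set to zero, then $\cN$ is $\pi$-periodic in $\theta$, so $\Pi\cN=0$. Hence $\Pi\cN=O(t^b)$ on $D_{\rho_j}$. By \eqref{proj}, $p_\tau=O(t^b\sqrt t/\rho_j)$ on $D_{\rho_j/2}$. So $|p-p_\infty|\le t^{b-o(1)}\sqrt t/\ell$ for a real polynomial map $p_\infty$ with $p_\infty(0)=0$.

Let $\Gamma$ be the curve $z\mapsto(\int_0^zp_\infty,z)$. Let $h(x)$ be the arclength parameter of the point of $\Gamma$ nearest to $x$. Take $\eps_*$ small. Since $\xi(0,t)=o(\sqrt t)$, the tube over $|z|\le2\eps_*\ell$ lies within $O(\sqrt t)$ of $\Gamma$. On it, therefore,
\[
h=z+O(\ell^2),\qquad \bar\nabla h=\frac{(p_\infty,1)}{\sqrt{1+|p_\infty|^2}}+O(\sqrt t).
\]
Decrease $b$. By Cauchy's estimates, the bounds on $T-T_\infty$, $p-p_\infty$ and $v-v_*$ give
\[
S_z=p_\infty\cdot\e+\frac{T_*'(z)}{\sqrt{2(t+T_*(z))}}+O\Big(t^b\frac{\sqrt t}\ell\Big),\qquad H=\frac{1+O(t^b)}{\sqrt{2(t+T_*(z))}} .
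\]
The formula for $\nu$ now yields $w=T_*'(h)+O(t^{1+b}/\ell)$.
\end{proof}

\subsection{From the central tube to a full neighbourhood}

We now allow all $m\ge2$, and assume that (a) does not hold. Since $P\nu=|A|^2\nu$, we have $(P-|A|^2)J=O(H)$. Also $(P-|A|^2)H=0$. Hence
\begin{equation}\label{weq}
\mathcal Lw=O(1),\qquad \mathcal L=P-2\nabla\log H\cdot\nabla .
\end{equation}

\begin{proposition}[Slope estimate]\label{slope}
The origin is the only singular point with $t\ge0$ in some neighbourhood of $(0,0)$. On $\{|h|\ge\eps_*\ell/2\}$ we have $w=(1+o(1))T_*'(h)$.
\end{proposition}

\begin{proof}
Let $\Omega_\rho$ be the set of regular points near the origin with $t\ge0$ and $\eps_*\ell/2\le|h|\le\rho$. Since the tangent flow is a cylinder, $|x|\lesssim|h|$ there. Given a point of $\Omega_\rho$, put $t'=(4|h|/\eps_*)^m$. By avoidance, $M_t$ lies within $2\sqrt{t'}$ of $M_{t'}$. Near our point, $M_{t'}$ is the central tube, whose radius is $\asymp\sqrt{t'}$. So the regularity scale at the point is $\lesssim|h|^{m/2}$. We may therefore fix $C_2$ so that
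\[
\vartheta=\min\big\{1,(C_2H|h|^{m/2})^{-1/2}\big\}
\]
is at most $1/2$ on $\Omega_\rho$.

Fix $\eta>0$. Let $\mathcal E=|w-T_*'(h)|$ and $\Xi=\eta|T_*'(h)|+L|h|^m$, where $L=L(\rho)$ is so large that $\mathcal E<\Xi$ for $|h|\ge\rho/2$. We claim that, if $\rho$ is small, then
\begin{equation}\label{barrier}
\mathcal E\le(2-\vartheta)\Xi\quad\text{on }\Omega_\rho .
\end{equation}
Since $|h|^m=o(|T_*'(h)|)$, this gives the estimate for $w$. Since $|w|\le2/H$, it also gives $H\lesssim1/|T_*'(h)|$ near the origin. Every point of the flow is a limit of regular points from the past, so this excludes other singular points.

Suppose that \eqref{barrier} fails for a sequence $\rho\to0$. The positive part of $(\mathcal E-(2-\vartheta)\Xi)/H$ tends to zero as $H\to\infty$. So it attains a maximum $a>0$ at a regular point $X$ with $|h|<\rho/2$. Thus
\begin{equation}\label{touch}
\mathcal E\le(2-\vartheta)\Xi+aH,\qquad\text{with equality at }X .
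\end{equation}
At $X$ we have $|h|/\sqrt t\to\infty$. For $m\ge3$ this is automatic, and for $m=2$ it follows from Proposition \ref{central}. Convergence to the tangent flow then gives $H|h|\to\infty$ at $X$.

Rescale by $H(X)$ about $X$ and pass to a model. On bounded backward regions of the rescaled flow, \eqref{touch} remains valid. Indeed, a point of such a region outside $\Omega_\rho$ lies in the central tube and has $t\lesssim|h|^m$, so $\mathcal E=o(|T_*'(h)|)$ there. Let $\Theta$ be the value of $\vartheta\Xi+aH$ at $X$, and put
\[
y=\pm(w-w(X))/\Theta,
\]
where the sign is that of $w-T_*'(h)$ at $X$.

At $X$ we have $1/(H|h|)=o(\vartheta)$. So $\Xi$ and $T_*'(h)$ vary by $o(\Theta)$ on bounded rescaled regions. Also $H^{-2}\lesssim|h|^m\vartheta=o(\Theta)$, so by \eqref{weq} we have $\mathcal Ly=o(1)$ after rescaling. By \eqref{touch}, $y$ is bounded above by a constant depending only on the model. Where the rescaled $H$ is at most $1/4$, we have $\vartheta\ge(2-o(1))\vartheta(X)$, and so $y\le-3/4+o(1)$.

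Thus $(y+\frac12)_+$ is bounded, is a subsolution up to an error $o(1)$, vanishes where $H\le1/4$, and equals $1/2$ at $X$. This contradicts the maximum principle on the part of the model where $H\ge1/5$. For the sphere, the cylinder and the oval, that part is empty in the distant past. For the bowl it is a fixed compact domain moving by translation, on which solutions with zero boundary values decay exponentially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neck}]
Assume that (a) fails. By Propositions \ref{central} and \ref{slope}, on every model $\langle e_3,\nu\rangle$ is a constant multiple of $H$. So the model is a cylinder with axis $e_3$ if $J\to0$ at the base points, and a bowl with that axis otherwise. By compactness, for every $c'>0$ there is $c''>0$ such that near the origin
\begin{equation}\label{pos}
A/H+c'\,\nabla h\otimes\nabla h\ge c''g .
\end{equation}

Fix $\rho$ small. A component of $M_t\cap\{|h|<\rho\}$ near the origin which misses the central tube would contain a local minimum of $|h|$. This is a nondegenerate critical point, near the tip of a bowl. It persists as $t$ increases, and $|h|$ decreases along it. So it eventually enters the central tube, where $h$ has no critical points. Hence $M_t\cap\{|h|<\rho\}$ is connected.

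Follow the level curves of $h$ outwards from the central tube, for as long as $|J|$ stays below a small constant $\delta$. Let $\mathsf r=\frac1{2\pi}\int|\nabla h|$, integrated over the level curve. Since $\Delta h=q+O(1)$, the divergence theorem gives
\begin{equation}\label{flux}
\mathsf rH=1+O(\delta'),\qquad \frac{d}{dh}\mathsf r^2=(2+O(\delta'))T_*'(h)+O(\mathsf r^2).
\end{equation}
Here $\delta'\to0$ as $\delta$, $\rho$ and $t$ tend to zero.

On a side where $T_*>0$, \eqref{flux} gives $\mathsf r^2\asymp t+T_*(h)$. So $J^2\lesssim T_*'^2/T_*=o(1)$, and $|J|$ never reaches $\delta$. This side is an annulus, which we call a \emph{horn}, and on it
\begin{equation}\label{horn}
H^{-2}=(2+o(1))(t+T_*(h)).
\end{equation}

On a side where $T_*<0$ we have $m\ge3$. Put
\[
V=\ell/t .
\]
By \eqref{flux}, $\mathsf r^2$ decreases outwards at the rate $\asymp|T_*'(h)|\gtrsim1/V$, starting from a value $\asymp t$. So $|J|$ reaches $\delta$ at a level $|h|\asymp\ell$. There $H\asymp V$, and the flow is close to a bowl at a bounded rescaled distance from its tip. Thus this side closes up in a \emph{cap}, on which
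\begin{equation}\label{cap}
H^{-2}\asymp V^{-1}\big(|h-h_{\rm tip}|+V^{-1}\big),\qquad |h_{\rm tip}|\asymp\ell .
\end{equation}
The possible signs of $T_*$ on the two sides give (b), (c) and (d).
\end{proof}

\subsection{Two auxiliary functions}

All our weights are built from the functions $d$ and $f$ below. At a conical point we set $m=2$. In all cases $\ell=t^{1/m}$ and $V=\ell/t\ge t^{-1/2}$. In case (c) we choose the sign of $h$ so that the cap lies in $\{h<0\}$.

\begin{lemma}\label{aux}
Let $\eps>0$. The following holds for $R$ large, and $\rho$ and $t$ small.

(1) At a conical point, let $d=|x|$ on $\{R\ell\le|x|\le\rho\}$. In case (b), let $d=|h|$ on $\{R\ell\le|h|\le\rho\}$. In case (c), there is a function $d(h,t)\asymp h-h_{\rm tip}+1/V$ on all of $\{h\le\rho\}$ with $|d_h-1|+d|d_{hh}|\le\eps$. In each case $|\nabla d|\le2$, $d\gtrsim1/V$, and
\begin{gather}
|\nabla^2d|\lesssim\frac1d,\quad|\nabla^3d|+|\nabla d_s|\lesssim\frac Vd,\quad|d_s|\lesssim V,\quad|d_{ss}|\lesssim\frac{V^2}d+\frac Vt,\label{D1}\\
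|A|^2+H^2\le\frac5{4t}+\frac{CV}d,\qquad|\nabla H^2|\lesssim V\Big(\frac1t+\frac Vd\Big),\label{D2}\\
\nabla^2d\ge-\frac\eps d\,g;\qquad\text{if }|\nabla d|<\tfrac12,\text{ then }d\asymp\frac1V\text{ and }\nabla^2d\ge\frac cd\,g .\label{D3}
\end{gather}

(2) At a conical point let $f=|x|^2$, and in case (b) let $f=h^2$. On $\{f\le\rho^2\}$ we have $|\nabla^kA|\lesssim t^{-(k+1)/2}$, and
\begin{gather}
\frac1{mt}\nabla^2f+2HA\le\frac{1+\eps}t\,g,\label{f1}\\
\big||\nabla f|^2-4f\big|+|\nabla^2f(\nabla f,\nabla f)-8f|+t|HA(\nabla f,\nabla f)|\le\eps f+C_\eps t,\label{f2}\\
|f_s|+\sqrt t\,(|\nabla f_s|+|\nabla^3f|)+t|f_{ss}|\lesssim1 .\label{f3}
\end{gather}
\end{lemma}

\begin{proof}
At a conical point, $\nabla^2|x|^2=2g-2\langle x,\nu\rangle A$ and $\partial_s|x|^2=-2H\langle x,\nu\rangle$. All statements follow from \eqref{cone} on the ends, and from the convergence to the shrinker on $\{|x|\le R\sqrt t\}$. For \eqref{f1}, note that a shrinking flow satisfies $2tH=\langle x,\nu\rangle$.

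At a neck, $\nabla^2h=\bar\nabla^2h|_{TM}+qA/H$ and $h_s=q=-HJ$. Let $d_0=|h|+\ell$ in case (b), and $d_0=h-h_{\rm tip}+1/V$ in case (c). The estimates for $w$, together with \eqref{horn} and \eqref{cap}, give
\[
|q|\lesssim1/d_0,\qquad 1/d_0\lesssim H\lesssim V .
\]
Interior estimates for the equation of $J$, at the scale $1/H$, then give
\begin{equation}\label{hest}
|\nabla^2h|+|h_s|+H^{-1}(|\nabla^3h|+|\nabla h_s|)+H^{-2}|h_{ss}|\lesssim1/d_0 .
\end{equation}
Also $|\nabla^kA|\lesssim H^{k+1}$ and $A\ge-o(H)g$.

In case (b) all models are cylinders, so $|\nabla h|=1+o(1)$ and $A/H=g-\nabla h\otimes\nabla h+o(1)$. Moreover $hq>0$ for $|h|\ge\ell$. Since $hT_*'=(m+o(1))T_*$, formula \eqref{horn} gives $2tH^2+2hq/m=1+o(1)$. These facts and \eqref{hest} imply (1) and (2).

In case (c), \eqref{horn} and \eqref{cap} give $H^2\lesssim V/d_0$. For any fixed $\eps'>0$ we also have
\begin{equation}\label{qsign}
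q\ge-Ct^b/\ell,\qquad q>0\text{ if }|h|\ge\eps'\ell,\qquad q\asymp1/d_0\text{ if }h\le-\eps'\ell .
\end{equation}
The tip moves with speed $\asymp V$. Hence $k=-h_{\rm tip}+1/V$ is a Lipschitz function of $\ell$, and we extend it to $\R$. Following \cite{Li}, take a mollifier $\chi$ and a small $\eps''>0$, and define $d$ implicitly by
\[
d=h+\int k(\ell+\eps''\sigma d)\,\chi(\sigma)\,d\sigma .
\]
Then $d\asymp d_0$, the derivatives of order $i$ of $d$ in $(h,\ell)$ are $O(d^{1-i})$, and $|d_h-1|+d|d_{hh}|\le C\eps''$. Together with \eqref{hest} and \eqref{qsign}, this gives \eqref{D1}, \eqref{D2} and the first part of \eqref{D3}. If $|\nabla d|<1/2$, then $|J|\ge1/2$. The point then lies in a compact part of a bowl, where $A\ge cHg$ and $q\asymp H\asymp V\asymp1/d$. This gives the second part of \eqref{D3}.
\end{proof}

\section{A conditional backwards uniqueness theorem}\label{sec:cond}

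From now on $M_t$ and $N_t$ are surviving components. The limit $M_0$ is connected. Its points of type (a) are exactly its non-isolated singular points, so they form an open and closed subset. As $M_0$ has a regular point, this subset is empty. Points of type (d) and compact singularities do not occur either. Thus $M_0$ has finitely many singular points, and each is conical or of type (b) or (c). It follows that $|A|\lesssim1/t$, and that the regularity scale is $\gtrsim\min(\sqrt t,1/|A|)$. The same holds for $N_t$.

\subsection{One flow as a graph over the other}

For $x\in M_t$ and a small constant $c_0$, put
\[
r=c_0\min(\sqrt t,1/|A|),\qquad\gap(x,t)=\dist(x,N_t),\qquad\gap^*(x,t)=\sup_{M_t\cap B(x,r)}\gap .
\]
Call $(x,t)$ \emph{good} if $\gap^*\le t^{n_0}$, and \emph{bad} otherwise. Here $n_0$ is a large fixed number.

\begin{lemma}\label{graph}
The following holds for small $t$.
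\begin{enumerate}
\item Near a good point, $N$ is the normal graph over $M$ of a unique small function $u$. At that point $|u|+|\nabla u|+|\nabla^2u|\le Ct^{-C}(\gap^*)^{1/2}$, and
\begin{equation}\label{ueq}
|Pu|\le(|A|^2+1)|u|+|\nabla u| .
\end{equation}
\item Fix $n$ and $0<c'<c$. If $\gap\le\exp(-t^{-c})$ on $M_t\cap B(x',t^n)$ for some $x'\in M_t\cap B(x,r)$, then $\gap^*(x,t)\le\exp(-t^{-c'})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both flows have regularity scale $\gtrsim t$. In either case, interpolation on a ball whose radius is a power of $t$ gives nearby points of $M_t$ and $N_t$ at which the tangent planes nearly agree and $|A_N|\le|A_M|+1$. If $c_0$ is small, the regularity scale of $N$ there is therefore at least $100r$. So in $B(x,10r)$ both surfaces are single graphs over one plane, with scale invariant analytic bounds. Interpolation gives the estimate in (1). The equation $Pu=|A|^2u$ holds up to quadratic terms with coefficients $O(t^{-C})$, so \eqref{ueq} follows if $n_0$ is large. For (2), the three balls inequality for analytic functions gives $\gap^*\le C\exp(-c_nt^{-c}/|\log t|)$.
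\end{proof}

\subsection{The Carleman inequality}

A \emph{weight} is a function $\psi$ on the flow $M$, together with auxiliary functions $\kappa$ and $\omega>0$ and a tangent vector field $Z$. We require $\psi$, $\kappa$, $Z$ and their derivatives up to order three to be $O(t^{-C})$. Put
\begin{gather*}
D=\partial_s+2\nabla\psi\cdot\nabla,\qquad Q=\psi_s+|\nabla\psi|^2,\qquad G=4\nabla^2\psi-2HA,\\
B=\Delta\psi+\tfrac12(\kappa-H^2),\qquad E=DQ-\kappa Q+\operatorname{div}Z-|Z|^2/\omega .
\end{gather*}
Since $\partial_sg=-2HA$,
\begin{equation}\label{DQ}
DQ-\kappa Q=\psi_{ss}-\kappa\psi_s+4\nabla\psi_s\cdot\nabla\psi+(4\nabla^2\psi+2HA-\kappa g)(\nabla\psi,\nabla\psi).
\end{equation}

\begin{definition}
A weight is \emph{admissible} on a set if on that set, uniformly as $t\to0$, we have $G+\kappa g\ge3\omega g$, $\omega\gtrsim1/t$, $E>0$ and
\[
\mathrm{Err}:=t^{-2}+\kappa^2+|A|^4+|\nabla\psi|^2+|\nabla B|^2/\omega=o(E).
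\]
\end{definition}

Adding $n\log t$ to $\psi$ changes $E$ by $O(t^{-2}+\kappa^2)$, so it preserves admissibility.

\begin{lemma}[Carleman inequality]\label{carl}
Let $\psi$ be admissible outside a set $\mathcal X$. There is $t_1>0$ such that the following holds. If $v$ has compact support in $\{0<t<t_1\}$ and $|Pv|\le(|A|^2+1)|v|+|\nabla v|+F$, then
\[
\iint e^{2\psi}v^2\le C\iint e^{2\psi}F^2+C\iint_{\mathcal X}t^{-C}e^{2\psi}(v^2+|\nabla v|^2).
\]
If $\mathcal X$ is empty, $t_1$ and $C$ depend only on the bounds in the definition of admissibility.
\end{lemma}

\begin{proof}
Let $y=e^\psi v$. Then
\[
e^\psi Pv+\tfrac12(\kappa-H^2)y=(Dy+By)+(-\Delta y-Qy).
\]
Along $D$, the metric changes at the rate $G$ and the area form at the rate $2\Delta\psi-H^2=2B-\kappa$. Integrate by parts, and add $\iint\operatorname{div}(y^2Z)=0$. This gives $2\iint(Dy+By)(-\Delta y-Qy)=\iint I$, where
\[
I=(G+\kappa g)(\nabla y,\nabla y)+(DQ-\kappa Q+\operatorname{div}Z)y^2+2y(\nabla B+Z)\cdot\nabla y .
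\]
Hence $\iint I\le\iint e^{2\psi}(Pv)^2+\frac14(\kappa-H^2)^2y^2$. The integrand on the right is at most $C(\mathrm{Err}\,y^2+|\nabla y|^2+e^{2\psi}F^2)$. Outside $\mathcal X$ we have $I\ge\omega|\nabla y|^2+(E-\mathrm{Err})y^2$, which absorbs the first two of these terms when $t$ is small. On $\mathcal X$ all coefficients are $O(t^{-C})$.
\end{proof}

\subsection{A global weight}

\begin{proof}[Proof of Theorem \ref{cond}]
By \eqref{fast} all points are good for small $t$. The function $u$ and its first two derivatives are $O(\exp(-t^{-\beta}))$ for every $\beta<1$. Fix $\beta\in[3/4,1)$ with $\beta\ge1-1/(2m)$ at every singular point of $M_0$. We use
\[
\psi=\alpha t^{-\beta}+\varphi,\qquad\kappa=\frac3{2t},\qquad\alpha\ge1,
\]
where $\varphi$ and $Z$ are supported near the singular points and do not depend on $\alpha$. The first term of $\psi$ does not affect $G$ or $\mathrm{Err}$. It contributes $\alpha\beta(\beta-\frac12)t^{-2-\beta}$ to $E$. We show that $\psi$ is admissible everywhere, uniformly in $\alpha$. Unless stated otherwise, $Z=0$ and $\omega=c/t$.

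\emph{Regular points and points of type (b).} Take $\varphi=0$. Then $G\ge-\frac5{4t}g$ and $\mathrm{Err}=O(t^{-2})$.

\emph{Conical points.} Take $\varphi=-\chi(|x|^2/t)$, where $\chi$ is concave, $\chi'=1/8$ on $[0,R^2]$ and $\chi=0$ on $[2R^2,\infty)$. With $\theta=8\chi'\in[0,1]$, we get from \eqref{f1} and \eqref{cone}, for large $R$,
\[
G\ge-\theta\Big(\frac{\nabla^2|x|^2}{2t}+2HA\Big)-(1-\theta)\,2HA\ge-\frac5{4t}g .
\]
Both $\mathrm{Err}$ and the contribution of $\varphi$ to $E$ are $O(t^{-2})$.

\emph{Points of type (c).} Fix $0<\eta<\min(b,1/(8m))$, and apply Lemma \ref{aux} with $\eps\ll\eta$. Take
\[
\varphi=Vt^{-\eta}d^{1+\eta/2},\qquad\Lambda=\frac{\partial\varphi}{\partial d},\qquad\gamma=\frac\Lambda d,\qquad Z=c_1\gamma\nabla\varphi,
\]
with $c_1$ small, and cut $\varphi$ off between $h=\rho/2$ and $h=\rho$. Since $t\lesssim d\lesssim1$,
\[
Vt^{-\eta/2}\lesssim\Lambda\lesssim Vt^{-\eta}=o(1/t).
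\]
In the cutoff region $|\nabla^2\varphi|=o(1/t)$. Elsewhere
\[
\nabla^2\varphi\ge\Lambda d_h\,qA/H+\tfrac\eta4\gamma\,\nabla h\otimes\nabla h-C\Lambda g .
\]
Where $q\ge0$, the bound $q\lesssim1/d$ and \eqref{pos} give $\nabla^2\varphi\ge(cq-C)\Lambda g$. Where $q<0$, \eqref{qsign} gives $\Lambda|q|\lesssim t^{-1+b-\eta}$. So $\nabla^2\varphi\ge-o(1/t)g$ everywhere.

Choose $\eps'$ so small that $2HA\le\frac5{4t}g$ on $\{h\ge-\eps'\ell\}$. On this set $G+\kappa g\ge\frac ctg$. Also $d\gtrsim\ell$ there, so $\gamma\lesssim t^{-1-\eta}$. By \eqref{D1} and \eqref{DQ}, both $\mathrm{Err}$ and the contributions of $\varphi$ and $Z$ to $E$ are
\[
O\big(\Lambda t^{-2}+\Lambda^2t^{-1-2\eta}\big)=O(t^{-3+1/m-4\eta})=o(t^{-2-\beta}).
\]

On the cap $\{h\le-\eps'\ell\}$ we have $q\asymp1/d$ and $d\lesssim\ell$. Hence $\nabla^2\varphi\ge c\gamma g$, while $1/t+|A|^2\lesssim V/d=o(\gamma)$. So we may take $\omega=c\gamma$. By \eqref{D1} and \eqref{D2},
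\[
|\varphi_{ss}|+\kappa|\varphi_s|\lesssim\gamma V^2,\qquad|\nabla\varphi_s|+|\nabla\gamma|+|\nabla B|\lesssim\gamma V .
\]
In particular $\operatorname{div}Z\ge cc_1\gamma^2-C\gamma V|\nabla\varphi|$. For small $c_1$, \eqref{DQ} gives
\[
E\ge c\gamma(|\nabla\varphi|^2+\gamma)-C\gamma V^2,\qquad\mathrm{Err}\lesssim\gamma V^2+|\nabla\varphi|^2 .
\]
By \eqref{D3}, either $|\nabla\varphi|\ge\Lambda/2$ or $\gamma\asymp\Lambda V$. In both cases $V^2=o(|\nabla\varphi|^2+\gamma)$. This proves admissibility.

Now apply Lemma \ref{carl}, with $\mathcal X$ empty, to $v=\zeta(t)u$. Here $\zeta=1$ for $t\le t_1/2$, and $\zeta=0$ near $t_1$. The decay of $u$ allows us to remove a cutoff at $t=0$. We obtain
\[
\iint_{\{t<t_1/2\}}e^{2\alpha t^{-\beta}+2\varphi}u^2\le Ce^{2\alpha(t_1/2)^{-\beta}},
\]
with $C$ independent of $\alpha$. Letting $\alpha\to\infty$ gives $u=0$ for $t<t_1/2$. Both surfaces are closed and connected, so $M_t=N_t$.
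\end{proof}

\section{Rate of convergence}\label{sec:rate}

\subsection{Propagation of smallness}

The Carleman inequality can only be applied where one flow is a graph over the other. The next lemma removes this restriction.

\begin{lemma}\label{prop}
Consider a family of continuous functions $\psi$ on the flow $M$, each of which is a weight on $\{\psi>0\}$, with uniform polynomial bounds. Assume the following.
\begin{enumerate}
\item For each $\psi$, the function $e^{2\psi}\gap^*$ is bounded on $\{\psi>0\}$.
\item For some $C_0$, the weights are uniformly admissible on $\{\psi>0,\ e^{2\psi}\gap^*>C_0\}$.
\item For some $c>0$, every bad point $(x,t)$ with $\psi>0$ and $t<c$ satisfies $\sup_{M_t\cap B(x,r)}\psi\ge\psi(x,t)+t^{-c}$.
\end{enumerate}
Then $\gap\le Ct^{-C}e^{-\psi}$, with $C$ independent of $\psi$.
\end{lemma}

\begin{proof}
Choose $n$ large and then $t_1$ small, both independently of $\psi$. Let $\psi_*$ be the supremum of $\max(\psi,0)$ over the points that are bad or have $t\ge t_1/2$. By (1), (3) and Lemma \ref{graph}(2), the bad points with $\psi>0$ stay away from $t=0$. So $\psi_*<\infty$.

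Let $v=\chi(\psi-\psi_*)u$, where $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. The support of $v$ consists of good points. Apply Lemma \ref{carl} to $v$ with the weight $\psi-\psi_*+n\log t$. The errors from $\chi$ lie in $\{\psi\le\psi_*+2\}$. On the exceptional set, $e^{\psi}(|u|+|\nabla u|)\le Ct^{-C}$ by (2) and Lemma \ref{graph}(1). For large $n$, both contributions are uniformly bounded. By (1), the error from a cutoff at $t=0$ tends to zero. Thus
\[
\iint t^{2n}e^{2(\psi-\psi_*)}v^2\le C .
\]
Apply the local maximum estimate for \eqref{ueq} on parabolic balls whose radius is a high power of $t$. It gives
\begin{equation}\label{pt}
\gap\le Ct^{-C}e^{\psi_*-\psi}
\end{equation}
on $\{\psi\ge\psi_*+3\}$. Elsewhere \eqref{pt} is trivial.

It remains to bound $\psi_*$ uniformly. If $\psi_*$ is large, there is a bad point $(x,t)$ with $\psi\ge\psi_*-1$. The polynomial bound on $\psi$ forces $t$ to be small. By (3) and \eqref{pt}, $\gap\le\exp(-t^{-c/2})$ on a ball centred in $B(x,r)$ whose radius is a fixed power of $t$. By Lemma \ref{graph}(2) the point is good, a contradiction.
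\end{proof}

In the next three subsections, the origin is a point of $M_0$ that is conical or of type (b) or (c). We call horns ends as well. We assume that along one end, $N_0$ is regular and coincides with $M_0$. For a neck, we take this end to be $\{h>0\}$. Each weight below is replaced by its positive part and extended by zero.

\subsection{Into the singularity}

\begin{proposition}\label{in}
In case (c), for each $\beta<1$ we have $\gap^*\lesssim\exp(-t^{-\beta})$ on a neighbourhood of the origin. In the other cases, for each $\beta<1-1/m$ there is $R$ such that $\gap^*\lesssim\exp(-t^{-\beta})$ on the part of the given end where $d\ge4R\ell$.
\end{proposition}

\begin{proof}
Fix a small $\eta\in(0,1/(10m))$, and apply Lemma \ref{aux} with $\eps\ll\eta$. On the given end, together with the cap in case (c), let
\[
\psi=t^{-1+\eta}\big(d^{1+\eta}-a-k(t)\big),\qquad0<a<1 .
\]
Here $k=-t^{4\eta}$ in case (c), and $k=(2R\ell)^{1+\eta}$ otherwise. Cut $\psi$ off between $d=\rho/4$ and $d=\rho/2$. By Theorem \ref{reg}, $e^{2\psi}\gap^*$ is uniformly bounded in the cutoff region. For fixed $a$ and small $t$, the set $\{\psi>0\}$ stays away from the origin. So Theorem \ref{reg} also gives hypothesis (1) of Lemma \ref{prop}.

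We check admissibility on the rest of $\{\psi>0\}$. Put
\begin{gather*}
\Lambda=(1+\eta)t^{-1+\eta}d^\eta,\qquad\gamma=\Lambda/d,\qquad\Sigma=|\nabla\psi|^2+\gamma,\\
\kappa=\frac3{2t}+\eta\gamma|\nabla d|^2,\qquad\omega=c\Big(\gamma+\frac1t\Big),\qquad Z=c_1\gamma\nabla\psi .
\end{gather*}
Then $\nabla\psi=\Lambda\nabla d$ and $\nabla^2\psi=\Lambda\nabla^2d+\eta\gamma\nabla d\otimes\nabla d$. We have $\Lambda\gtrsim t^{-1+2\eta}$, which exceeds $V$ by a power of $t$. By \eqref{D2} and \eqref{D3},
\begin{gather*}
G+\kappa g\ge3\omega g,\\
(4\nabla^2\psi+2HA-\kappa g)(\nabla\psi,\nabla\psi)\ge(c\gamma-3/t)|\nabla\psi|^2 .
\end{gather*}
By \eqref{D3}, either $|\nabla\psi|\asymp\Lambda$ or $\gamma\asymp\Lambda V$. In both cases
\[
V^2=o(\Sigma),\qquad\kappa\Lambda^2\lesssim\omega\Sigma .
\]
For both choices of $k$, we have $\Lambda V+t^{-2+\eta}|k|=o(\Lambda^2)$ on $\{\psi>0\}$. So \eqref{D1} gives
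\begin{gather*}
\psi_s=(1-\eta)\psi/t+o(\Lambda^2),\qquad\nabla\psi_s=(1-\eta)\nabla\psi/t+O(\gamma V),\\
\psi_{ss}=(1-\eta)(2-\eta)\psi/t^2+O(\gamma V^2)+o(\Lambda^2/t).
\end{gather*}
Since $0<\psi\le\Lambda d+o(t\Lambda^2)$, it follows that $\psi_{ss}-\kappa\psi_s\ge-\eta|\nabla\psi|^2/t-o(\omega\Sigma)$. Adding the terms in \eqref{DQ}, we find
\[
DQ-\kappa Q\ge\Big(c\gamma+\frac{1-5\eta}t\Big)|\nabla\psi|^2-o(\omega\Sigma).
\]

For small $c_1$ this absorbs $|Z|^2/\omega$. Also $\operatorname{div}Z=c_1\gamma\Delta\psi+o(\omega\Sigma)$. Where $|\nabla d|\ge1/2$, we have $|\gamma\Delta\psi|\lesssim\gamma^2=o(\omega\Sigma)$. Elsewhere $\gamma\Delta\psi\ge c\gamma^2\asymp\omega\gamma$. Hence $E\gtrsim\omega\Sigma$. On the other hand $|\nabla B|\lesssim\omega V$, and so
\[
\mathrm{Err}\lesssim\omega V^2+\gamma^2|\nabla d|^2+|\nabla\psi|^2=o(\omega\Sigma).
\]
This proves hypothesis (2), uniformly in $a$.

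For hypothesis (3), note that $r\gtrsim1/V$. Within $B(x,r)$ the function $d$ increases by at least $c/V$, thanks either to its gradient or, by \eqref{D3} and \eqref{D1}, to its Hessian. So $\psi$ increases by $c\Lambda/V$, which is at least a negative power of $t$.

Apply Lemma \ref{prop} and let $a\to0$. In case (c), the limiting weight is at least $t^{-1+5\eta}$ near the origin. In the other cases it is $\gtrsim t^{-1+\eta}\ell^{1+\eta}$ where $3R\ell\le d\le\rho/4$. Theorem \ref{reg} covers the rest of the end. As $\eta$ is arbitrarily small, the proposition follows.
\end{proof}

This completes case (c). In the remaining cases we use the function $f$ of Lemma \ref{aux}.

\subsection{Across the singularity}

\begin{proposition}\label{across}
At a conical point or in case (b), there is $\eta\in(0,1/(4m))$ such that
\[
\gap^*\lesssim\exp\big(-t^{-1+7/(4m)}\big)\quad\text{on }\{\sqrt f\le\ell\,t^{-3\eta/4}\}.
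\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{in} with an exponent larger than $1-5/(4m)$. For a small parameter $t_2$, let $\ell_2=2R\,t_2^{1/m}$, and consider times $t\in[t_2/2,2t_2]$.

In case (b), redefine $d=20\ell_2-h$, so that $d\asymp|h|+\ell$ on $\{d\ge\ell_2\}$. At a conical point, let $d=|x|$ on all the ends. By \eqref{hest} and Lemma \ref{aux}, on $\{d\ge\ell_2\}$ the estimates \eqref{D1} hold, $|\nabla d|\ge1/2$, and $|\nabla^2d|\le C_3/d$ for some $C_3\ge1$.

On $\{d\le3\ell_2\}$ we have $\gap^*\lesssim\exp(-t^{-1+5/(4m)})$. In case (b) this is Proposition \ref{in}. At a conical point it follows from Proposition \ref{in} by a bounded number of applications of Lemma \ref{graph}(2), because the shrinker is connected.

Fix $n\ge9C_3+1$, and then $\eta$ with $(n+2)\eta<1/(4m)$. Let
\[
\psi=L\Big[(\ell_2/d)^n-t_2^{n\eta}-4(t/t_2-1)^2\Big],\qquad L=t_2^{-1+3/(2m)},
\]
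cut off between $d=2\ell_2$ and $d=\ell_2$. In the cutoff region $e^{2\psi}\gap^*$ is uniformly bounded. Hypothesis (1) of Lemma \ref{prop} is trivial, since $\{\psi>0\}$ stays away from $t=0$.

On the rest of $\{\psi>0\}$ we have $d\le\ell_2t_2^{-\eta}$. There $\Lambda=nL(\ell_2/d)^n/d$ and $\gamma=\Lambda/d$ satisfy
\[
\Lambda\gtrsim Vt^{-1/(2m)+(n+1)\eta},\qquad V^2+L/t+\gamma=o(\Lambda^2),\qquad1/t=o(\gamma).
\]
We have $\nabla\psi=-\Lambda\nabla d$ and $\nabla^2\psi=(n+1)\gamma\nabla d\otimes\nabla d-\Lambda\nabla^2d$. Take $\kappa=5C_3\gamma$, $\omega=\gamma/4$ and $Z=0$. Then $G+\kappa g\ge3\omega g$, and the last term in \eqref{DQ} is at least $\gamma|\nabla\psi|^2$. By \eqref{D1}, the other terms in \eqref{DQ} and $\mathrm{Err}$ are $o(\gamma\Lambda^2)$. This is hypothesis (2). Hypothesis (3) holds because $r\asymp\sqrt t$, and $\Lambda\sqrt t$ is at least a negative power of $t$.

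Apply Lemma \ref{prop} and evaluate at $t=t_2$. On $\{2\ell_2\le d\le\ell_2t^{-\eta}/2\}$ we have $\psi\ge Lt^{n\eta}$, which gives the claim.
\end{proof}

\subsection{Out of the singularity}

\begin{proposition}\label{out}
At a conical point or in case (b), $\gap\lesssim e^{-c/t}$ on a fixed neighbourhood of the origin, for some $c>0$.
\end{proposition}

\begin{proof}
Let $\eta$ be as in Proposition \ref{across}. Put $\mu=1/m$ and $\beta=1-2\mu+\eta$. Choose $\kappa_0$ with $2-2\mu<\kappa_0<1+\beta$; note that $\kappa_0>1$. Apply Lemma \ref{aux}(2) with a small $\eps$. For a small parameter $t_2$, let
\[
\psi=\alpha(t^{-\beta}-t_2^{-\beta})-\frac{\mu f}{4t},\qquad\alpha=\frac{\mu\rho^2}8\,t_2^{\beta-1}\ge1 .
\]
On $\{\psi>0\}$ we have $t<t_2$ and $f\le4\alpha t^{1-\beta}/\mu\le\rho^2/2$. Also $\alpha t^{-\beta}\lesssim1/t$ there, so the polynomial bounds are uniform.

Take $\kappa=\kappa_0/t$, $\omega=c/t$ and $Z=0$. By \eqref{f1}, $G+\kappa g\ge3\omega g$. With $\sigma=f/t$, the estimates \eqref{f2} and \eqref{f3} give
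\begin{align*}
tQ&=\beta\alpha t^{-\beta}-\tfrac14\mu(1-\mu)\sigma+O(\eps\sigma+C_\eps),\\
t^2DQ&=(1+\beta)\beta\alpha t^{-\beta}-\tfrac14(2-2\mu)\mu(1-\mu)\sigma+O(\eps\sigma+C_\eps).
\end{align*}
By the choice of $\kappa_0$, we get $t^2E\gtrsim\alpha t^{-\beta}+\sigma$ for small $\eps$ and $t$. Since $t^2\,\mathrm{Err}\lesssim1+t\sigma$, the weights are uniformly admissible.

For fixed $t_2$, we have $\sqrt f\lesssim\ell t^{-\eta/2}$ on $\{\psi>0\}$. Since $\beta<1-7/(4m)$, Proposition \ref{across} gives hypothesis (1) of Lemma \ref{prop}. By the same proposition, bad points with small $t$ have $\sqrt f\ge\ell t^{-3\eta/4}$. There $r|\nabla\psi|\gtrsim t^{-3\eta/4}$, which gives hypothesis (3).

Apply Lemma \ref{prop} and evaluate at $t=t_2/2$. There $\psi\ge c/t$ on $\{f\le c\rho^2\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Both components are surviving. Let $\mathcal S$ be the finite set of points of $M_0$ that are singular for $M$ or for $N$. Let $\mathcal Z$ be the set of points of $M_0\setminus\mathcal S$ near which $M_0$ and $N_0$ coincide. It is nonempty and open, and by analyticity it is closed in $M_0\setminus\mathcal S$.

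Let $x_0\in\mathcal S$ lie in the closure of $\mathcal Z$. For the flow $M$, this point is conical (possibly regular), or of type (b) or (c), and $\mathcal Z$ contains one of its ends. By Propositions \ref{in} and \ref{out}, for each $\beta<1$ we have $\gap\lesssim\exp(-t^{-\beta})$ near $x_0$. In particular $M_0\subset N_0$ near $x_0$, so $\mathcal Z$ contains every end at $x_0$.

Thus the closure of $\mathcal Z$ is open and closed in the connected set $M_0$, and so it equals $M_0$. The estimate \eqref{fast} now holds near each point of $\mathcal S$, and by Theorem \ref{reg} it holds near each point of $\mathcal Z$. Compactness of $M_0$ completes the proof.
\end{proof}

\begin{thebibliography}{CCMS}

\bibitem[An]{An} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

\bibitem[ADS]{ADS} S. Angenent, P. Daskalopoulos and N. Sesum, \emph{Unique asymptotics of ancient convex mean curvature flow solutions}, J. Differential Geom. 111 (2019).

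\bibitem[AV]{AV} S. Angenent and J. Vel\'azquez, \emph{Degenerate neckpinches in mean curvature flow}, J. Reine Angew. Math. 482 (1997).

\bibitem[BK]{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem[Br]{Br} S. Brendle, \emph{Embedded self-similar shrinkers of genus 0}, Ann. of Math. 183 (2016).

\bibitem[Ch]{Ch} J. Chen, \emph{Degenerate neckpinches at the first $N$ singular times}, arXiv:2611.01419.

\bibitem[CCMS]{CCMS} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Revisiting generic mean curvature flow in $\R^3$}, arXiv:2409.01463.

\bibitem[CS]{CS} O. Chodosh and F. Schulze, \emph{Uniqueness of asymptotically conical tangent flows}, Duke Math. J. 170 (2021).

\bibitem[CHH]{CHH} K. Choi, R. Haslhofer and O. Hershkovits, \emph{Ancient low-entropy flows, mean-convex neighborhoods, and uniqueness}, Acta Math. 228 (2022).

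\bibitem[CM]{CM} T. Colding and W. Minicozzi, \emph{Uniqueness of blowups and \L ojasiewicz inequalities}, Ann. of Math. 182 (2015).

\bibitem[DH]{DH} J. M. Daniels-Holgate and O. Hershkovits, \emph{Backwards uniqueness for mean curvature flow with asymptotically conical singularities}, arXiv:2507.16805.

\bibitem[DHS]{DHS} J. M. Daniels-Holgate, O. Hershkovits and G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

\bibitem[EF]{EF} L. Escauriaza and F. J. Fern\'andez, \emph{Unique continuation for parabolic operators}, Ark. Mat. 41 (2003).

\bibitem[ESS]{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, \emph{Backward uniqueness for parabolic equations}, Arch. Ration. Mech. Anal. 169 (2003).

\bibitem[Fr]{Fr} A. Friedman, \emph{On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations}, J. Math. Mech. 7 (1958).

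\bibitem[HW]{HW} O. Hershkovits and B. White, \emph{Nonfattening of mean curvature flow at singularities of mean convex type}, Comm. Pure Appl. Math. 73 (2020).

\bibitem[Hu]{Hu} H. Huang, \emph{Backwards uniqueness of the mean curvature flow}, Geom. Dedicata 203 (2019).

\bibitem[HZ]{HZ} Y. Huang and X. Zhao, \emph{On the rate of convergence of cylindrical singularity in mean curvature flow}, arXiv:2510.23499.

\bibitem[Il]{Il} T. Ilmanen, \emph{Problems in mean curvature flow}, 2003.

\bibitem[LP]{LP} M. Lees and M. H. Protter, \emph{Unique continuation for parabolic differential equations and inequalities}, Duke Math. J. 28 (1961).

\bibitem[Li]{Li} G. Lieberman, \emph{Regularized distance and its applications}, Pacific J. Math. 117 (1985).

\bibitem[MRR]{MRR} P. Martin, L. Rosier and P. Rouchon, \emph{On the reachable states for the boundary control of the heat equation}, Appl. Math. Res. Express (2016).

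\bibitem[Sch]{Sch} F. Schulze, \emph{Uniqueness of compact tangent flows in mean curvature flow}, J. Reine Angew. Math. 690 (2014).

\bibitem[SWX]{SWX} A. Sun, Z. Wang and J. Xue, \emph{Regularity of cylindrical singular sets of mean curvature flow}, arXiv:2509.01707.

\bibitem[SX]{SX} A. Sun and J. Xue, \emph{Generic mean curvature flows with cylindrical singularities I: the normal forms and nondegeneracy}, arXiv:2210.00419.

\bibitem[W14]{W14} L. Wang, \emph{Uniqueness of self-similar shrinkers with asymptotically conical ends}, J. Amer. Math. Soc. 27 (2014).

\bibitem[W16]{W16} L. Wang, \emph{Asymptotic structure of self-shrinkers}, arXiv:1610.04904.

\bibitem[Wh03]{Wh03} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003).

\bibitem[Wh05]{Wh05} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).

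\bibitem[Ze]{Ze} L. Zeng, \emph{Finiteness of connected components of the singular set for mean curvature flow with cylindrical singularities}, arXiv:2612.10428.

\end{thebibliography}

\end{document}
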